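# The sharp density threshold for the equivalence of left and right convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borgs, Chayes, Kahn and Lovász proved that, for graphs of maximum degree $D$, left convergence is equivalent to right convergence for all weighted targets in which every vertex misses less than a $1/(2D)$ fraction of the weight. We determine the optimal constant for large $D$: it is $e/(e+1)=0.731\ldots$ in place of $1/2$. For triangle-free graphs it is $1$. The proof also gives an optimal spectral gap for Glauber dynamics on proper colourings of triangle-free graphs with $(1+\varepsilon)D$ colours, for large $D$.

## 1. Introduction

Graphs $G$ are finite and simple, with $|G|$ vertices and maximum degree at most $D$. Sequences $(G_n)$ satisfy $|G_n|\to\infty$. A sequence is *left convergent* if, for every $r$, the law of the $r$-ball around a uniformly random vertex converges.

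A *target* $H$ consists of a finite colour set $\Omega$, vertex weights $\alpha_a>0$ normalised to have sum $1$, and symmetric edge weights $\beta_{ab}\ge0$. Put
$$t(G,H)=\sum_{\sigma:V(G)\to\Omega}\ \prod_v\alpha_{\sigma_v}\prod_{uv\in E(G)}\beta_{\sigma_u\sigma_v},\qquad P(G,H)=\frac{\log t(G,H)}{|G|}.$$
The normalised summands form the *Gibbs measure*. Call $H$ *$D$-local* if $P(G_n,H)$ converges for every left convergent sequence. Scaling all edge weights does not affect this. When all $\beta_{ab}\le1$, put
$$M_{ab}=1-\beta_{ab},\qquad c(H)=\max_a\sum_b\alpha_bM_{ab}.$$
For proper $q$-colourings, $c(K_q)=1/q$.

### Previous results

* L. M. Lovász [10] showed that targets with all weights in $[e^{-1/(4eD)},e^{1/(4eD)}]$ are $D$-local. He also showed that convergence of $P(G_n,H)$ for all targets with weights close enough to $1$ implies left convergence. After scaling, his targets have $c(H)\le1/(2eD)$.
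* Borgs, Chayes, Kahn and L. Lovász [3] proved $D$-locality when $c(H)<1/(2D)$. To my knowledge, $1/2$ has remained the best constant valid for all targets. They also suggested that $K_q$ is $D$-local for $q\ge D+1$.
* More is known in special cases, through mixing results. For large $D$, Yang [15] proved an $\Omega(1/|G|)$ spectral gap for Glauber dynamics on colourings with $q\ge(1+1/e+\varepsilon)D$. This was also the best bound for triangle-free graphs. Chen and Liu [5] reached $q\ge(1+\varepsilon)D$ for girth at least five, where they also treat general spin systems. They identify $4$-cycles as the obstruction to their method.
* For edge weights in $[e^{-b},e^b]$, Li and Yang [9] proved strong spatial mixing when $(D-1)\tanh b<1$.

### New results

**Theorem 1.** Fix $\gamma>0$, and let $D$ be sufficiently large in terms of $\gamma$.

**(a)** If $\gamma<e/(e+1)$, then $(G_n)$ is left convergent if and only if $P(G_n,H)$ converges for every target with $c(H)\le\gamma/D$.

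**(b)** If $\gamma>e/(e+1)$, some target with positive weights and $c(H)\le\gamma/D$ is not $D$-local.

**(c)** For sequences of triangle-free graphs, the equivalence in (a) holds if $\gamma<1$ and fails if $\gamma>1$.

The positive statements rest on the following inequality. Here $\operatorname{Var}_v$ denotes variance conditional on all colours except that of $v$.

**Theorem 2.** Suppose that $\gamma<e/(e+1)$, or that $\gamma<1$ and $G$ is triangle-free. There are $K_0$ and $D_0$, depending only on $\gamma$, such that for $D\ge D_0$ and $c(H)\le\gamma/D$ the Gibbs measure satisfies
$$\operatorname{Var}F\le K_0\sum_v\mathbb E\operatorname{Var}_vF\qquad\text{for all }F.$$

In particular, take triangle-free graphs, $q\ge(1+\varepsilon)D$ and $D$ large. Then Glauber dynamics on proper $q$-colourings has spectral gap $\Omega_\varepsilon(1/|G|)$, and the convergence suggested in [3] holds. On the other hand, Theorem 1(b) disproves the natural extension of that suggestion to all targets with $c(H)<1/D$. The suggestion itself, for colourings of arbitrary graphs, is not settled here, and we do not estimate $D_0$.

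We also record the exact replacement for the constant $1/(4eD)$ of [10]. Unlike Theorems 1 and 2, this follows quickly from known arguments, chiefly that of [9].

**Proposition 3.** Let $D\ge3$. All targets with edge weights in $[e^{-b},e^b]$ and arbitrary vertex weights are $D$-local if and only if $b\le\frac12\log\frac D{D-2}$.

### Method

A colouring is a point configuration in $V\times\Omega$ with exactly one point above each vertex. Dropping this constraint gives a repulsive gas, which is controlled up to the threshold $e$ by the recursion of Michelen and Perkins [11].

Assuming a Poincaré inequality with any fixed constant $K$, we compare the two models through their generators, as in Stein's method [1]. For large $D$ this gives a Poincaré inequality whose constant does not depend on $K$. A continuity argument then removes the assumption.

The constant $e/(e+1)$ arises for a related reason in [15], where each colour class hides a hard-core model, and in the work of Davies and Perkins [7] on independent sets of a given size.

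## 2. Colourings as point configurations

In Sections 2–5 we assume one of the two hypotheses of Theorem 2 and take $D$ large. Put $\ell=1/(1-\gamma)$. The letter $C$ denotes constants depending only on $\gamma$.

A *system* consists of $G$, a target with $c(H)\le\gamma/D$ and all $M_{ab}<1$, and fixed colours $\tau_u$ on some set of *pinned* vertices. Let $V$ be the set of unpinned vertices, and let $\mathbb E$ refer to the conditional Gibbs measure on $\Omega^V$.

Put $X=V\times\Omega$ and $X_v=\{v\}\times\Omega$, and define
$$m(v,a)=\alpha_a\prod_{u\sim v,\ u\text{ pinned}}(1-M_{a\tau_u}),\qquad J\big((u,a),(v,b)\big)=\mathbf 1_{u\sim v}M_{ab}.$$
Integrals over $X$ are taken with respect to $m$, and $\|\cdot\|$ is the norm of $L^2(m)$. Write $J_x=J(x,\cdot)$. Then
$$m(X_v)\le1,\qquad \int_{X_v}J_x\le\frac\gamma D\mathbf 1_{u\sim v}\quad(x\in X_u).\tag{1}$$
In particular, the operator $Jf(x)=\int J_xf$ has norm at most $1$.

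For a finite multiset $\xi$ in $X$ and functions $f:X\to\mathbb R$, $h:X\to[0,1]$, put
$$N_f(\xi)=\sum_{x\in\xi}f(x),\qquad W_h(\xi)=\prod_{x\in\xi}(1-h(x)),\qquad \nabla_xF(\xi)=F(\xi+x)-F(\xi).$$
With $h\oplus h'=h+h'-hh'$, we have $W_hW_{h'}=W_{h\oplus h'}$ and $\nabla_xW_h=-h(x)W_h$.

Regard a colouring $\sigma$ as a set with one point $\sigma_v$ in each $X_v$, and let $\sigma^v=\sigma-\sigma_v$. Given $\sigma^v$, the point $\sigma_v$ has density $W_{J_x}(\sigma^v)/\Lambda_v$ at $x\in X_v$, where
$$\Lambda_v=\int_{X_v}W_{J_x}(\sigma^v)\,dx\in[1-\gamma,1].$$
The lower bound follows from $\prod(1-a_i)\ge1-\sum a_i$, and it persists when points are removed from $\sigma$. So the conditional density is at most $\ell$.

Let $\mathbb E_v$ denote expectation given $\sigma^v$. Let $L=\sum_v(\mathbb E_v-I)$, with Dirichlet form $\mathcal E(F)=\sum_v\mathbb E\operatorname{Var}_vF$. If $F$ is also defined on the sets $\sigma^v$, then
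$$\mathcal E(F)\le\sum_v\mathbb E\big(F(\sigma)-F(\sigma^v)\big)^2=\sum_v\int_{X_v}\mathbb E\Big[\Lambda_v^{-1}\big(W_{J_x}(\nabla_xF)^2\big)(\sigma^v)\Big]dx.\tag{2}$$
The *Poincaré constant* is the least $K$ such that $\operatorname{Var}F\le K\mathcal E(F)$ for all $F$.

Define the *activities* $\lambda_x=\lambda_v=\mathbb E\Lambda_v^{-1}\in[1,\ell]$ for $x\in X_v$. The two hypotheses of Theorem 2 are distinguished only in the next lemma.

**Lemma 4.** There is $\kappa=\kappa(\gamma)<e$ such that $\lambda_x\int J_x\le\kappa$ for all $x$.

*Proof.* If $\gamma<e/(e+1)$, take $\kappa=\gamma\ell$.

For triangle-free $G$ we use the usual local uniformity calculation (compare [8]). Let $\mathbb E'$ refer to the system with $v$ deleted. Restoring $v$ reweights this law by $\Lambda_v$, so $\lambda_v=1/\mathbb E'\Lambda_v$.

Suppose $v$ has $d$ unpinned neighbours $u$. Under $\mathbb E'$, condition on the colours of all other vertices. The neighbours become independent. By (1), the conditional means $p_u(x)$ of $J(x,\sigma_u)$ satisfy $p_u\le\ell/D$ and $\int_{X_v}p_u\le\gamma/D$. Jensen's inequality shows that the conditional mean of $\Lambda_v$ is
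$$\int_{X_v}\prod_u(1-p_u)\ge m(X_v)\exp\Big(-\frac y{1-\ell/D}\Big),\qquad y=\frac{\gamma d}{D\,m(X_v)}.$$
Since $m(X_v)\ge1-\gamma(D-d)/D\ge d/D$, we have $y\le\gamma$. Hence
$$\lambda_x\int J_x\le\lambda_v\gamma d/D\le\gamma e^{\gamma/(1-\ell/D)},$$
and the right side tends to $\gamma e^\gamma<e$. ∎

Call a random multiset *$\eta$-stable* if $\operatorname{Var}N_f\le\eta\,\mathbb EN_{f^2}$ for all $f$. This is a form of spectral independence. The next lemma is the standard local-to-global argument; see [4].

**Lemma 5.** Let $\xi$ be a random multiset in $X$ of finite mean size. Give its points independent uniform marks in $[0,1]$. Let $\zeta_\theta$ consist of the points with mark above $\theta$, and put $\xi_\theta=\xi-\zeta_\theta$. Suppose that, for all $\theta$, every conditional law of $\xi_\theta$ given $\zeta_\theta$ is $\eta$-stable. Then, for bounded $F$,
$$\operatorname{Var}F(\xi)\le\theta^{-\eta}\,\mathbb E\operatorname{Var}(F(\xi)\mid\zeta_\theta).$$

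*Proof.* Let $\mathcal V(\theta)=\mathbb E\operatorname{Var}(F\mid\zeta_\theta)$ and $n_x=\mathbb E[\xi_\theta(x)\mid\zeta_\theta]$. As $\theta$ decreases, a point at $x$ is revealed at rate $n_x/\theta$. The martingale $\mathbb E[F\mid\zeta_\theta]$ then jumps by $f(x)=\operatorname{Cov}(F,\xi_\theta(x)\mid\zeta_\theta)/n_x$. Its quadratic variation gives
$$\mathcal V'(\theta)=\theta^{-1}\,\mathbb E\sum_xn_xf(x)^2.$$
The sum equals $\operatorname{Cov}(F,N_f(\xi_\theta)\mid\zeta_\theta)$. By Cauchy–Schwarz and stability, it is at most $\eta\operatorname{Var}(F\mid\zeta_\theta)$. Integrate $\mathcal V'\le\eta\mathcal V/\theta$ up to $\mathcal V(1)=\operatorname{Var}F$. ∎

## 3. The gas

The *gas* associated with a system is the law on multisets
$$\hat\mu(\xi)\propto\prod_x\frac{(\lambda_xm(x))^{\xi(x)}}{\xi(x)!}\prod_{\text{pairs of points }x,y\text{ of }\xi}(1-J(x,y)).$$
Hats refer to this law. It is reversible for the generator $\hat L=L_-+L_+$, where
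$$L_-F(\xi)=\sum_{x\in\xi}\big(F(\xi-x)-F(\xi)\big),\qquad L_+F=\int\lambda_xW_{J_x}\nabla_xF\,dx.$$
The Dirichlet form is
$$\hat{\mathcal E}(F)=\int\lambda_x\hat{\mathbb E}\big[W_{J_x}(\nabla_xF)^2\big]dx=\hat{\mathbb E}\sum_{x\in\xi}\big(F(\xi)-F(\xi-x)\big)^2.$$

Put $\hat Z(h)=\hat{\mathbb E}W_h$ and $\hat\rho_h(x)=\lambda_x\hat Z(h\oplus J_x)/\hat Z(h)\le\lambda_x$. Detailed balance gives
$$\frac{\partial\log\hat Z(h)}{\partial h(y)}=-m(y)\hat\rho_h(y).\tag{3}$$
In particular, $\hat{\mathbb E}\xi(y)=m(y)\hat\rho_0(y)$. Integrating (3) along $s\mapsto h\oplus sJ_x$ gives a version of the recursion in [11]:
$$\hat\rho_h(x)=\lambda_x\exp\Big(-\int\hat\rho_{h\oplus sJ_x}(y)\,dk(s,y)\Big).\tag{4}$$
Here $dk=J(x,y)(1-h(y))\,ds\,dy$ is a measure on $[0,1]\times X$. Its mass $|k|$ satisfies $|k|\le1$ and $\lambda_x|k|\le\kappa$. Consequently $\hat\rho_h(x)\ge e^{-\ell}\lambda_x$.

**Lemma 6.** The gas satisfies $\widehat{\operatorname{Var}}F\le C\hat{\mathcal E}(F)$ and
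$$\|f\|^2/C\le\widehat{\operatorname{Var}}N_f\le C\|f\|^2.$$

*Proof.* We first show that every gas with activities $0<\lambda'_x\le\lambda_x$ is $C$-stable. Replace $\lambda'$ by $\lambda'e^{zf}$, and let a dot denote $d/dz$ at $z=0$. Write $\rho$ for the functions $\hat\rho$ of this gas. Let
$$\Phi=\sup_{h,x}|\dot\rho_h(x)|/\sqrt{\rho_h(x)},$$
which is finite by compactness. If $I$ denotes the integral in (4), then differentiation and Cauchy–Schwarz give
$$\frac{|\dot\rho_h(x)|}{\sqrt{\rho_h(x)}}\le\sqrt{\lambda'_x}\,|f(x)|+\Phi\sqrt{\lambda'_x|k|\,Ie^{-I}}\le\|\sqrt{\lambda'}f\|_\infty+\Phi\sqrt{\kappa/e}.$$
So the operator $T:f\mapsto\dot\rho_0/\rho_0$ is bounded by $e^{\ell/2}/(1-\sqrt{\kappa/e})$ in the norm $\|\sqrt{\lambda'}f\|_\infty$. This bounds its eigenvalues. In $L^2(\rho_0m)$, the operator $T$ is self-adjoint with quadratic form $\operatorname{Var}N_f$. Stability follows.

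Given $\zeta_\theta$, the multiset $\xi_\theta$ is a gas with activities $\theta\lambda_xW_{J_x}(\zeta_\theta)$, so Lemma 5 applies. Take $\theta=1/(2\ell)$, and couple two copies of the dynamics of this conditional gas that differ by one point. The discrepancy dies at rate $1$ and creates new discrepancies at rate at most $1/2$. By path coupling, the semigroup contracts Lipschitz constants by $e^{-t/2}$, so its spectral gap is at least $1/2$. The conditional Dirichlet forms average to $\theta\hat{\mathcal E}(F)$. This proves the Poincaré inequality for bounded $F$, and hence in general by truncation.

The upper bound on $\widehat{\operatorname{Var}}N_f$ follows at once. For the lower bound, $\hat LN_f$ has mean zero and $|\nabla_x\hat LN_f|\le(|f|+\ell J|f|)(x)$. Thus $\hat{\mathbb E}(\hat LN_f)^2\le C\|f\|^2$, and
$$e^{-\ell}\|f\|^2\le\hat{\mathcal E}(N_f)=-\widehat{\operatorname{Cov}}(N_f,\hat LN_f)\le C\|f\|\,(\widehat{\operatorname{Var}}N_f)^{1/2}.\qquad∎$$

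We next solve the Poisson equation of the gas approximately, using functions that can be transferred to colourings. For an integer $A\ge1$ let
$$\mathcal T_A=\Big\{h:X\to[0,1]\ :\ \int h\le A,\ \ \int_{X_v}h\le A/D\text{ for all }v\Big\}.$$
Note that $J_x\in\mathcal T_1$ and $\mathcal T_A\oplus\mathcal T_B\subseteq\mathcal T_{A+B}$.

If $\Psi=\int W_h\,d\nu(h)$ for a finite signed measure $\nu$ on $\mathcal T_A$, call
$$\omega(x)=\int h(x)\,d|\nu|(h)$$
a *majorant* of $\Psi$. Let $[\Psi]_A$ be the infimum of $\|\omega\|$ over all such representations. This seminorm decreases in $A$ and vanishes on constants. Since $|\nabla_x\Psi|\le\omega(x)$, we have $\hat{\mathcal E}(\Psi)\le\ell[\Psi]_A^2$.

**Lemma 7.** For each $\varepsilon>0$ there is $A=A(\gamma,\varepsilon)$ such that every $U_0$ with $[U_0]_1\le1$ can be written as $U_0=-\hat L\Psi+R$, where
$$[\Psi]_A,\ [R]_A\le A,\qquad\hat{\mathcal E}(\Psi)\le C,\qquad\hat{\mathcal E}(R)\le\varepsilon^2.$$

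*Proof.* Let $S_t=e^{tL_-}$. Then
$$S_tW_h=W_{e^{-t}h},\qquad L_+W_h=-\int\lambda_xh(x)W_{h\oplus J_x}\,dx.$$
So $[S_tU]_B\le[U]_B$. If $U$ is represented on $\mathcal T_B$ with majorant $\omega$, then $L_+U$ has a majorant at most $\ell(B\omega+J\omega)$. Hence $[L_+U]_{B+1}\le\ell(B+1)[U]_B$.

Define $U^{(0)}_t=S_tU$ and $U_t^{(j+1)}=\int_0^tS_{t-s}L_+U_s^{(j)}ds$. By induction,
$$[U_t^{(j)}]_{B+j}\le\binom{B+j}j(\ell t)^j[U]_B.$$
Applying $\partial_t-\hat L$ to $\sum_{j\le k}U_t^{(j)}$ gives $-L_+U_t^{(k)}$. The seminorm $[\cdot]_{B+k+1}$ of this error tends to zero as $k\to\infty$, uniformly for $t\le1/(2\ell)$. This time range does not depend on $B$.

Given $T,\delta>0$, we can therefore concatenate $\lceil2\ell T\rceil$ such partial sums. This gives a continuous, piecewise differentiable path $(U_t)_{t\le T}$ starting at $U_0$, with defect $d_t=(\partial_t-\hat L)U_t$, such that
$$[U_t]_B\le B,\qquad[d_t]_B\le\delta$$
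for some $B=B(\gamma,T,\delta)$.

By Lemma 6 and the spectral theorem, $e^{t\hat L}$ contracts $\hat{\mathcal E}^{1/2}$ by $e^{-t/C}$. Duhamel's formula gives
$$\hat{\mathcal E}(U_t)^{1/2}\le\sqrt\ell\,(e^{-t/C}+T\delta).$$
Put $\Psi=\int_0^TU_t\,dt$ and $R=U_T-\int_0^Td_t\,dt$. Choose $T$ large, and then $\delta\le T^{-2}$ small. ∎

## 4. Comparing the system with its gas

**Proposition 8.** There is $\eta=\eta(\gamma)$ with the following property. For every $K$, if $D\ge D_1(\gamma,K)$, then every system with Poincaré constant at most $K$ is $\eta$-stable.

Throughout this section the system has Poincaré constant at most $K$. The symbol $o(1)$ refers to $D\to\infty$ with $\gamma,K,A$ fixed. It is uniform in everything else, including $|V|$ and $|\Omega|$. The constants $C$ do not depend on $K$ or $A$.

By (1), removing the point $\sigma_u$ changes $\Lambda_v^{-1}$ by at most $\ell^2\mathbf 1_{u\sim v}/D$. Hence $\operatorname{Var}\Lambda_v^{-1}\le K\ell^4/D$ by (2). Also $\mathbb Eh(\sigma_v)^2\le\ell A/D$ for $h\in\mathcal T_A$. Therefore
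$$\Theta_{h,v}:=\Lambda_v^{-1}-\lambda_v+\lambda_vh(\sigma_v)\qquad\text{satisfies}\qquad\mathbb E\Theta_{h,v}^2=o(1).\tag{5}$$
The same bound holds for $\Theta_{h,v}(\sigma^u)$, where the last term is omitted if $u=v$.

**Lemma 9.** Uniformly for $h\in\mathcal T_A$ and $v\in V$,
$$\mathbb EW_h(\sigma^v)=\hat Z(h)+o(1),\qquad\mathbb E[\Lambda_v^{-1}W_h(\sigma^v)]=\lambda_v\hat Z(h)+o(1).$$

*Proof.* Let $Z(h)=\mathbb EW_h(\sigma)$. Both statements hold with $Z$ in place of $\hat Z$, by (5) and the bound on $h(\sigma_v)$. It remains to compare $Z$ with $\hat Z$.

Conditioning on one vertex at a time gives
$$Z(h)\ge\prod_v\Big(1-\ell\int_{X_v}h\Big)\ge e^{-2\ell A}.\tag{6}$$
For $y\in X_v$,
$$\frac{\partial Z(h)}{\partial h(y)}=-m(y)\,\mathbb E[\Lambda_v^{-1}W_{h\oplus J_y}(\sigma^v)].$$
Put $\rho_h(x)=\lambda_xZ(h\oplus J_x)/Z(h)\le\ell$. It follows that
$$\frac{\partial\log Z(h)}{\partial h(y)}=-m(y)\big(\rho_h(y)+o(1)\big).\tag{7}$$
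So $\rho$ satisfies (4) up to $o(1)$ on each $\mathcal T_A$.

Let $\delta_A$ be the upper limit, as $D\to\infty$, of the supremum of $|\sqrt{\rho_h(x)}-\sqrt{\hat\rho_h(x)}|$ over the systems in question, $h\in\mathcal T_A$ and $x\in X$. Taking square roots in (4) gives the map
$$g\mapsto\sqrt{\lambda_x}\exp\big(-\tfrac12\|g\|_{L^2(k)}^2\big).$$
Since $r\mapsto e^{-r^2/2}$ is $e^{-1/2}$-Lipschitz, this map is $\sqrt{\kappa/e}$-Lipschitz in the supremum norm. Thus $\delta_A\le\sqrt{\kappa/e}\,\delta_{A+1}$. All $\delta_A$ are at most $\sqrt\ell$, so they all vanish. Integrating (3) and (7) along $s\mapsto sh$ now gives $Z(h)=\hat Z(h)+o(1)$. ∎

**Lemma 10.** Let $[\Psi]_A\le A$, and put $Q_v=\int_{X_v}W_{J_x}\nabla_x\Psi\,dx$. Then

1. $\mathcal E(\Psi)\le\hat{\mathcal E}(\Psi)+o(1)$;
2. $\mathcal E(L\Psi-\hat L\Psi)^{1/2}\le\ell^2\big(\sum_v(\hat{\mathbb E}Q_v)^2\big)^{1/2}+o(1)$.

*Proof.* Fix a representation $\nu$ whose majorant satisfies $\|\omega\|\le2A$. We have
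$$W_{J_x}(\nabla_x\Psi)^2=\iint h(x)h'(x)W_{h\oplus h'\oplus J_x}\,d\nu(h)\,d\nu(h').$$
By Lemma 9, the right side of (2) is $\hat{\mathcal E}(\Psi)+o(1)\|\omega\|^2$. This proves part 1.

For part 2 we first show that
$$\Big(\sum_v\mathbb EQ_v(\sigma^v)^2\Big)^{1/2}\le\Big(\sum_v(\hat{\mathbb E}Q_v)^2\Big)^{1/2}+o(1).\tag{8}$$
Here $Q_v=-\int\!\int_{X_v}h(x)W_{h\oplus J_x}\,dx\,d\nu(h)$. By Lemma 9, $\mathbb EQ_v(\sigma^v)$ differs from $\hat{\mathbb E}Q_v$ by $o(1)\int_{X_v}\omega$. The squares of these errors sum to $o(1)$.

For the variances, note that
$$|\nabla_yQ_v|\le\int h(y)\Big(\int_{X_v}h\Big)d|\nu|(h)+\int_{X_v}J_y\,\omega.$$
The first term is at most $A\omega(y)/D$, and its sum over $v$ is at most $A\omega(y)$. The square of the second is at most $D^{-1}\int_{X_v}J_y\omega^2$. The Poincaré inequality and (2) give
$$\sum_v\operatorname{Var}Q_v(\sigma^v)\le2K\ell(A^2+1)\|\omega\|^2/D=o(1).$$
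This proves (8).

On colourings,
$$L\Psi=L_-\Psi+\sum_v\Lambda_v^{-1}Q_v(\sigma^v),\qquad\hat L\Psi=L_-\Psi+\sum_v\lambda_vQ_v(\sigma).$$
Since $J$ vanishes on $X_v\times X_v$, their difference is
$$\Delta(\sigma)=-\int\sum_v\Theta_{h,v}\int_{X_v}h(x)W_{h\oplus J_x}(\sigma^v)\,dx\,d\nu(h).$$
Define $\Delta(\sigma^u)$ by the same formula with the point $\sigma_u$ removed. Remove it first from the factors $\Theta$, and then from the factors $W$. For $v\ne u$ the change in $\Theta_{h,v}$ does not depend on $h$, so it comes out of the $\nu$-integral. We obtain
$$|\Delta(\sigma)-\Delta(\sigma^u)|\le\frac{\ell^2}D\sum_{v\sim u}|Q_v(\sigma^v)|+\frac{\ell A}D\,\omega(\sigma_u)+Y(\sigma^u,\sigma_u),\tag{9}$$
where
$$Y(\sigma^u,y)=\int\sum_v|\Theta_{h,v}(\sigma^u)|\int_{X_v}h(x)\big(h(y)+J(x,y)\big)\,dx\,d|\nu|(h).$$

Measure the three terms of (9) in the norm $(\sum_u\mathbb E(\cdot)^2)^{1/2}$. By Cauchy–Schwarz, the first is at most $\ell^2$ times the left side of (8). The second is $o(1)$. For the third, Minkowski's inequality and (5) give, for fixed $y\in X_u$,
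$$\mathbb EY(\sigma^u,y)^2\le o(1)\,(A\omega+J\omega)(y)^2.$$
Given $\sigma^u$, the point $\sigma_u$ has density at most $\ell$. So the third term has norm $o(1)\|A\omega+J\omega\|=o(1)$. Part 2 follows from (2) and (8). ∎

*Proof of Proposition 8.* Let $\|f\|=1$. Among functions $\phi$ such that $\phi-f$ is constant on each $X_v$, choose one minimising $\widehat{\operatorname{Var}}N_\phi$. Lemma 6 gives $\|\phi\|\le C$. Minimality gives
$$\widehat{\operatorname{Cov}}(N_\phi,N_b)=0\quad\text{whenever $b$ has a constant value $b_v$ on each }X_v.\tag{10}$$

Put $U_0=D\sum_y\phi(y)(1-W_{\mathbf 1_y/D})$. On colourings, $U_0=N_\phi=N_f+\text{constant}$. Also $[U_0]_1\le\|\phi\|$. Since $\nabla_y(N_\phi-U_0)=\phi(y)(1-W_{\mathbf 1_y/D})$ and $\hat{\mathbb E}\xi(y)\le\ell$, we have $\hat{\mathcal E}(N_\phi-U_0)\le C/D$.

Assume $K\ge1$, and apply Lemma 7, rescaled, with $\varepsilon=1/K$. We get $U_0=-\hat L\Psi+R$ with $\hat{\mathcal E}(\Psi)\le C$, $\hat{\mathcal E}(R)\le C/K^2$, and $[\Psi]_A,[R]_A\le A=A(\gamma,K)$. For $b$ as in (10), Lemma 6 gives
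$$\sum_vb_v\lambda_v\hat{\mathbb E}Q_v=\hat{\mathcal E}(\Psi,N_b)=\widehat{\operatorname{Cov}}(U_0-N_\phi-R,\,N_b)\le\Big(\frac CK+o(1)\Big)\Big(\sum_vb_v^2\Big)^{1/2}.$$
Since $\lambda_v\ge1$, it follows that $(\sum_v(\hat{\mathbb E}Q_v)^2)^{1/2}\le C/K+o(1)$. With $\Delta=L\Psi-\hat L\Psi$, Lemma 10 now gives
$$\mathcal E(\Psi)\le C+o(1),\qquad\mathcal E(\Delta+R)^{1/2}\le C/K+o(1).$$

On colourings, $N_f=-L\Psi+\Delta+R+\text{constant}$, and $\mathcal E(N_f)\le\ell$. Therefore
$$\operatorname{Var}N_f=\mathcal E(N_f,\Psi)+\operatorname{Cov}(N_f,\Delta+R)\le\sqrt\ell\,\big(\mathcal E(\Psi)^{1/2}+K\mathcal E(\Delta+R)^{1/2}\big)\le C+o(1).$$
Finally, (6) gives $\mathbb EN_{f^2}\ge\int f(x)^2Z(J_x)\,dx\ge e^{-2\ell}$. This proves stability with a constant independent of $K$. ∎

## 5. The Poincaré inequality and locality

**Lemma 11.** Let $D\ge D_2(\gamma,K)$. Suppose that a system, and every system obtained from it by further pinning, is $\eta$-stable and has Poincaré constant at most $K$. Then its Poincaré constant is at most $5(8\ell)^\eta$.

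*Proof.* Let $S\subseteq V$ contain each vertex independently with probability $\theta=1/(8\ell)$. Put $\mathcal V_S=\mathbb E\operatorname{Var}(F\mid\sigma_{V\setminus S})$. By Lemma 5, it suffices to show that the average of $\mathcal V_S$ over $S$ is at most $5\mathcal E(F)$. We use a coordinatewise estimate in the spirit of [12].

Let $\Pi_v=I-\mathbb E_v$ and $\epsilon=2\ell/D$. In $L^2$ of the Gibbs measure, we claim that
$$\langle\Pi_u\psi,\Pi_v\psi\rangle\ge-\epsilon\,\mathbf 1_{u\sim v}\|\Pi_u\psi\|_2\|\Pi_v\psi\|_2\qquad(u\ne v).\tag{11}$$
For non-adjacent vertices the projections commute, and the claim follows. For adjacent vertices, fix all other colours. The conditional law of $\sigma_v$ is within total variation distance $\ell/D$ of its law with the edge $uv$ ignored, and likewise for $u$. So $\mathbb E_u\mathbb E_v$ contracts the oscillation of functions of $\sigma_v$ by $\epsilon^2$.

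Decompose the space orthogonally into irreducible lines and planes invariant under both projections. A line contributes a nonnegative amount to (11). In a plane, the ranges of $\mathbb E_u$ and $\mathbb E_v$ meet at an angle with cosine at most $\epsilon$, and hence so do the ranges of $\Pi_u$ and $\Pi_v$. Cauchy–Schwarz gives (11).

The operator $\sum_{v\in S}\Pi_v$ is at least $1/K$ on the orthogonal complement of the functions of $\sigma_{V\setminus S}$. In that complement, solve
$$\sum_{v\in S}\Pi_v\psi=F-\mathbb E[F\mid\sigma_{V\setminus S}].$$
Put $a_v=\|\Pi_vF\|_2$ and $r_v=\mathbf 1_{v\in S}\|\Pi_v\psi\|_2$. With Euclidean norms,
$$|a|^2=\mathcal E(F),\qquad\mathcal V_S\le a\cdot r,\qquad|r|^2\le K\mathcal V_S.$$
Pair the equation with $\Pi_v\psi$ and use (11). This gives $r\le a+Br$ entrywise, where $B$ is $\epsilon$ times the adjacency matrix of $G[S]$. Iterating $k$ times,
$$\mathcal V_S\le\sum_{j<k}a\cdot B^ja+|B^ka|\sqrt{K\mathcal V_S},$$
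and hence
$$\mathcal V_S\le2\sum_{j<k}a\cdot B^ja+K\,a\cdot B^{2k}a.$$

Fix $k$ with $4^k\ge K$. Each step of a walk of length $j$ goes either to one of at most $D$ new vertices or to one of at most $j$ earlier ones. So the average of $B^j$ over $S$ is a symmetric nonnegative matrix with row sums at most $(\epsilon(\theta D+j))^j$. This is at most $2^{-j}$ for $j\le2k$ and large $D$. Since $a$ does not depend on $S$, the average of $\mathcal V_S$ is at most $5|a|^2$. ∎

*Proof of Theorem 2.* Take $\eta$ from Proposition 8 and put $K_0=5(8\ell)^\eta$. Let $D$ be large enough for Proposition 8 and Lemma 11 with $K=2K_0$.

Fix $G$ and $H$, and let $H_s$ have edge weights $1-sM$. For $0\le s<1$, let $K(s)$ be the largest Poincaré constant among the finitely many pinnings of $(G,H_s)$. This function is continuous, and $K(0)\le1$ because the measure is then a product.

Proposition 8 and Lemma 11 show that $K(s)\le2K_0$ implies $K(s)\le K_0$. By continuity, $K(s)\le K_0$ for all $s<1$. The Gibbs measure and its one-vertex conditional laws are continuous at $s=1$, because $\Lambda_v\ge1-\gamma$. So the inequality holds for $H$ too. ∎

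We will use the following theorem of Chen, Liu and Vigoda [6]. Let $\mu$ be a fully supported Gibbs measure on a graph of maximum degree at most $D$. Suppose that, under every pinning, all one-vertex probabilities at unpinned vertices are at least $b>0$ and the influence matrix has largest eigenvalue at most $\eta$. (The latter follows from $\eta$-stability.) Then, for graphs large enough in terms of $D,b,\eta$, every law $\pi$ satisfies
$$\mathrm{KL}(\pi\|\mu)\le C_1(D,b,\eta)\sum_v\mathrm{KL}(\pi\|\pi\mathbb E_v).\tag{12}$$
Here $\pi\mathbb E_v$ is the law obtained by resampling $v$ according to $\mu$.

*Proof of Theorem 1(a) and of the positive part of (c).* Up to scaling, the class of targets contains all those with weights close enough to $1$. So the "if" direction follows from [10, Theorem 1].

Conversely, let $(G_n)$ be left convergent. For $s<1$, let $\mu$ be the Gibbs measure of $(G,H_s)$. Then
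$$\frac d{ds}P(G,H_s)=-\frac{\mu(U)}{|G|}\in[-\ell,0],\qquad U=\sum_{uv\in E(G)}\frac{M_{\sigma_u\sigma_v}}{1-sM_{\sigma_u\sigma_v}}.\tag{13}$$
The bound holds because each summand has conditional mean at most $\ell/D$ given $\sigma^v$. By dominated convergence, it suffices to show that $\mu(U)/|G_n|$ converges for each fixed $s<1$.

Implicit constants may now depend on $D,H,s$, but not on $G$. The preceding proof shows that all pinnings are $\eta$-stable, so (12) applies. Let $\pi_t$ be the law at time $t$ of the dynamics $L$, started from independent uniform colours. Put
$$\mathcal H(t)=\mathrm{KL}(\pi_t\|\mu),\qquad\mathcal I(t)=\sum_v\mathrm{KL}(\pi_t\|\pi_t\mathbb E_v).$$
Convexity of relative entropy and (12) give $-\mathcal H'\ge\mathcal I\ge\mathcal H/C_1$. Hence $\mathcal H(t)=O(|G|e^{-t/C_1})$.

Resampling $v$ changes $U$ by $O(1)$, so Pinsker's inequality gives $|\frac d{dt}\pi_t(U)|=O(\sqrt{|G|\,\mathcal I(t)})$. Integrating over unit intervals and using Cauchy–Schwarz,
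$$|\pi_t(U)-\mu(U)|=O(|G|e^{-t/(2C_1)}).$$

For fixed $t$, a chain of updates reaches a given vertex from distance $r$ with probability at most $(Dt)^r/r!$. So the expectation under $\pi_t$ of each summand of $U$ is determined, up to an arbitrarily small error, by a ball of bounded radius. Thus $\pi_t(U)/|G_n|$ converges. Now let $t\to\infty$. ∎

## 6. The Ising obstruction

Let $I_b$ be the target with colours $\pm1$, equal vertex weights and edge weights $e^{-bss'}$. The following fact is well known.

**Lemma 12.** If $(d-1)\tanh b>1$, there are $d$-regular graphs $\Gamma_n$ with girth tending to infinity such that $P(\Gamma_n,I_b)$ does not converge.

*Proof.* For a symmetric law $\pi$ on $\{\pm1\}^2$ with marginal $\pi_1$, define the Bethe functional
$$\mathcal B_\beta(\pi)=\tfrac d2\big(\mathbb E_\pi\log\beta-\mathrm{KL}(\pi\|\pi_1\otimes\pi_1)\big)-\mathrm{KL}(\pi_1\|\text{uniform}).$$
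In the configuration model on $n$ vertices, Stirling's formula gives $\mathbb E\,t(\Gamma,I_b)=\exp(n\max\mathcal B_\beta+o(n))$, where $\beta=e^{-bss'}$. By Jensen's inequality,
$$\mathcal B_\beta(\pi)\le\tfrac d2\log(\pi_1^{\mathsf T}\beta\pi_1)\le\tfrac d2\log\cosh b.$$
Each fixed lower bound on the girth holds with probability bounded away from zero. Markov's inequality therefore gives graphs with girth tending to infinity and $\limsup P\le\frac d2\log\cosh b$.

On their bipartite double covers, flipping the colours on one side changes the weights to $\beta'=e^{bss'}$. Ruozzi [13] proved that the partition function of a binary model with log-supermodular factors is at least its Bethe approximation. So these covers have $P\ge\max\mathcal B_{\beta'}$. For $\pi\propto e^{bss'+h(s+s')}$ and $\tau=\tanh b$,
$$\mathcal B_{\beta'}(\pi)=\tfrac d2\log\cosh b+\tfrac12h^2(1+\tau)\big((d-1)\tau-1\big)+O(h^3).$$
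This exceeds $\frac d2\log\cosh b$ for small $h>0$. Interleave the two sequences. ∎

These sequences are left convergent and eventually triangle-free. After scaling, $c(I_b)=(1-e^{-2b})/2$, and $(D-1)\tanh b>1$ is equivalent to $c(I_b)>1/D$. This completes Theorem 1(c).

*Proof of Proposition 3.* The stated condition is $(D-1)\tanh b\le1$, so necessity is Lemma 12.

For sufficiency we follow [9]. First assume $(D-1)\tanh b<1$, and allow vertex weights $\alpha_v(\cdot)$ that depend on $v$. If $v$ has neighbours $u_1,\dots,u_k$, then telescoping shows that its marginal satisfies
$$\frac{\mu_v(a)}{\mu_v(a')}=\frac{\alpha_v(a)}{\alpha_v(a')}\prod_i\frac{(\beta p_i)(a)}{(\beta p_i)(a')}.$$
Here $p_i$ is the marginal of $u_i$ in $G-v$, with the weights at $u_j$ multiplied by $\beta(a,\cdot)$ for $j<i$ and by $\beta(a',\cdot)$ for $j>i$.

By Birkhoff's theorem [2], $\beta$ contracts Hilbert's projective metric by a factor $\tanh b$. After the first step, the recursion has at most $D-1$ branches. So the weighted $r$-ball determines $\mu_v$ up to $O(((D-1)\tanh b)^r)$. Conditioning on one endpoint gives the same conclusion for edge marginals.

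Now let $(D-1)\tanh b\le1$, and interpolate with edge weights $\beta_{ab}^s$. The derivative of $P$ in $s$ is $|G|^{-1}\sum_{uv}\mathbb E\log\beta_{\sigma_u\sigma_v}$. It is bounded, and for each $s<1$ it converges along left convergent sequences. Integrate over $s\in[0,1]$. ∎

## 7. Sharpness of $e/(e+1)$

We prove Theorem 1(b), and may assume $e/(e+1)<\gamma<1$. We use gadgets with two phases, as in [14]. Our gadgets are cliques, which use up many ordinary colours and so raise the activity of six rare colours above the threshold. Links between cliques of three sizes then simulate $I_b$.

### Parameters

Choose $0<t_1<t_2<t_3<1$ and $g_1,g_2,g_3$ so that, with $z_j=t_j/(1-\gamma t_j)$,
$$\gamma>g_1>e/z_1>g_2>e/z_2>g_3>e/z_3.$$
This is possible because $\gamma/(1-\gamma)>e$. Thus $g_iz_j>e$ exactly when $i\le j$.

Consider
$$\varphi_{ij}(x,y)=x\log(ez_j/x)+y\log(ez_j/y)-g_ixy\qquad(x,y\ge0).$$
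Its maximisers are interior and satisfy $x=z_je^{-g_iy}$ and $y=z_je^{-g_ix}$. Exactly one solution has $x=y$, and it is a saddle point if $g_iz_j>e$. A solution with $g_i(x-y)=2r>0$ must satisfy
$$g_ix=\frac{re^r}{\sinh r},\qquad g_iy=\frac{re^{-r}}{\sinh r},\qquad\log(g_iz_j)=\log\frac r{\sinh r}+r\coth r.$$
The last expression tends to $1$ as $r\to0$ and has derivative $1/r-r/\sinh^2r>0$. So the maximisers are exactly
$$(a_{ij}+s\,d_{ij},\ a_{ij}-s\,d_{ij}),\qquad s=\pm1,$$
for some $a_{ij},d_{ij}$ with $d_{ij}>0$ if $i\le j$ and $d_{ij}=0$ otherwise.

Put
$$T_{ijk}=2e^{-g_i(a_{ij}+a_{ik})/2}\sinh(g_id_{ij}/2)\sinh(g_id_{ik}/2).$$
This is positive if $i\le\min(j,k)$ and zero otherwise. Take $w_1=w_3=1$ and $w_2>T_{123}/T_{223}$. Choose $\delta>0$ with $\delta d_{13}d_{23}<\min(d_{13},d_{23})\,d_{33}$. None of these parameters depends on $D$.

### The target

Let $p=D^{-1/4}$ and $N=pD$. There are six *rare* colours $i\pm$, for $i=1,2,3$, with vertex weights $pw_i$. The remaining weight is shared equally by $q=\lceil D/\gamma\rceil$ *ordinary* colours, each of weight $\alpha_0$. The nonzero entries of the symmetric matrix $M$ are:

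* $M_{aa}=1$ for each ordinary colour $a$;
* $M_{i+,i-}=g_i/(w_iN)$;
* the *weak* entries $M_{1\pm,2\mp}=\delta/(w_1w_2D)$, $M_{2\pm,3\mp}=1/(w_2w_3D)$ and $M_{1\pm,3\pm}=1/(w_1w_3D)$.

The weighted row sums are $\alpha_0\le\gamma/D$ and $(g_i+O(p))/D$. So $c(H)\le\gamma/D$ for large $D$.

Fix a small $\varepsilon>0$. Call an event *typical* if it fails with probability at most $e^{-\Omega_\varepsilon(\sqrt D)}$.

### One clique

A clique of *type $j$* has $k=\lfloor t_jD\rfloor$ vertices. Write the numbers of vertices with rare colours as $n_{i\pm}=w_iNu_{i\pm}$, and let $n$ be their sum. First ignore the weak entries. The total weight of colourings with these counts is
$$B_n\prod_{i,\pm}\frac{(pw_i)^{n_{i\pm}}}{n_{i\pm}!}\prod_i\Big(1-\frac{g_i}{w_iN}\Big)^{n_{i+}n_{i-}},\qquad B_n=(k)_n\,(q)_{k-n}\,\alpha_0^{k-n},$$
where $(k)_n$ is a falling factorial. The ratio
$$\frac{B_{n+1}}{B_n}=\frac{k-n}{\alpha_0(q-k+n+1)}$$
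decreases in $n$, and equals $(1+o(1))z_jD$ for $n=o(D)$.

The total weight for a given $n$ is therefore at most $B_0(O(N))^n/n!$, while $n=0$ has weight $B_0$. So $u$ lies in a fixed bounded set, except with probability $e^{-\Omega(N)}$. On that set, Stirling's formula gives the weight
$$B_0\exp\Big(N\sum_iw_i\varphi_{ij}(u_{i+},u_{i-})+o(N)\Big).$$
Hence, except with probability $e^{-\Omega_\varepsilon(N)}$, the vector $u$ is within $\varepsilon$ of one of the $2^j$ points $u_{i\pm}=a_{ij}\pm s_id_{ij}$. By symmetry, these neighbourhoods are equally likely.

The weak entries multiply the weight by a factor at most $1$. For bounded $u$ this factor is $\exp(-\sqrt D\,(\mathcal U(u)+o(1)))$, where
$$\mathcal U(u)=\sum_\pm(\delta u_{1\pm}u_{2\mp}+u_{2\pm}u_{3\mp}+u_{1\pm}u_{3\pm}).$$
Since $\sqrt D=o(N)$, typically $u$ is now within $\varepsilon$ of a point that minimises $\mathcal U$ among the $2^j$ points. At these points,
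$$\mathcal U=\text{constant}+2\big(-\delta s_1s_2d_{1j}d_{2j}-s_2s_3d_{2j}d_{3j}+s_1s_3d_{1j}d_{3j}\big).$$
For $j=3$ the three terms cannot all be negative, and the first has the smallest absolute value. So each type has exactly two minimisers, indexed by $s=\pm1$:
$$\text{type 1: }s_1=s;\qquad\text{type 2: }s_1=s_2=s;\qquad\text{type 3: }s_1=s,\ s_2=s_3=-s.\tag{14}$$

Define the *phase* $s$ of the clique to be the sign of $n_{1+}-n_{1-}$, with ties broken by a fair coin. It is uniformly distributed, because exchanging all signs preserves $H$.

### Links

In each clique, distinguish a *half* consisting of $\lfloor k/2\rfloor$ vertices. Take two independently coloured cliques of types $j<j'$, with phases $s,s'$. Add a vertex adjacent to both halves. Summing over its colour gives a factor $\Lambda\in[1-\gamma,1]$.

We use Hoeffding's inequality for sampling without replacement, noting that $N^2/D=\sqrt D$. Typically each half contains $n_{i\pm}/2+O(\varepsilon N)$ vertices of colour $i\pm$. So the numbers $h,h'$ of ordinary colours on the two halves are within $O(\varepsilon N)$ of values that do not depend on the phases.

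Given their sizes, these two sets of ordinary colours are independent and uniformly random. So typically $(q-h)(q-h')/q+O(\varepsilon N)$ ordinary colours are available to the new vertex, each with weight $\alpha_0$. The rare colours typically contribute
$$p\sum_{i,\pm}w_i\exp\big(-g_i(u_{i\mp}+u'_{i\mp})/2\big)+O(\varepsilon p).$$
By (14) and the addition formula for $\cosh$, typically
$$\Lambda=\Lambda_{jj'}+p\big(\vartheta_{jj'}ss'+O(\varepsilon)\big).$$
Here $\Lambda_{jj'}$ is deterministic and tends to $(1-\gamma t_j/2)(1-\gamma t_{j'}/2)$, and
$$\vartheta_{12}=T_{112}>0,\qquad\vartheta_{13}=T_{113}>0,\qquad\vartheta_{23}=T_{123}-w_2T_{223}<0.$$

A *link* between two cliques consists of $\lfloor1/p\rfloor$ such vertices, pairwise non-adjacent. Its normalised factor $Y=(\Lambda/\Lambda_{jj'})^{\lfloor1/p\rfloor}$ satisfies
$$|\log Y|=O(D^{1/4})\ \text{ always},\qquad\log Y=b_{jj'}ss'+O(\varepsilon)\ \text{ typically},\tag{15}$$
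where $b_{jj'}=\vartheta_{jj'}/\lim\Lambda_{jj'}$.

### The sequence

Define $b>0$ by
$$\tanh(b/2)=-\tanh b_{12}\tanh b_{23}\tanh b_{13},$$
and fix $d$ with $(d-1)\tanh b>1$. Both depend only on $\gamma$.

Given a $d$-regular graph $\Gamma$, form $\Gamma^*$ as follows. Replace each vertex by a clique of type 1. For each ordered pair $(u,v)$ of adjacent vertices, add a new clique of type 2 and a new clique of type 3. Join them by three links, in the order $u$, type 2, type 3, $v$. The maximum degree is at most $t_3D+2dD^{1/4}\le D$, and $|\Gamma^*|/|\Gamma|$ does not depend on $\Gamma$.

Up to a factor $e^{\text{constant}\cdot|\Gamma|}$, the number $t(\Gamma^*,H)$ is the expectation of the product of the link factors $Y$ over independently coloured cliques. Replace these factors one at a time by $e^{b_{jj'}ss'}$.

At each step, consider the law weighted by all the other factors. Each clique lies in at most $2d$ links. So the joint law of the two cliques concerned has density at most $e^{O(D^{1/4})}$ with respect to their independent law. The atypical event in (15) therefore contributes at most $e^{O(D^{1/4})-\Omega_\varepsilon(\sqrt D)}=o(1)$ to the expectation of either factor. Thus each replacement changes the logarithm of the total by $O(\varepsilon)$, uniformly in $\Gamma$.

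Now average over the phases of the cliques of types 2 and 3. Each ordered pair $(u,v)$ contributes a constant times $e^{-bs_us_v/2}$. Therefore
$$\frac{\log t(\Gamma^*,H)}{|\Gamma|}=C_D+P(\Gamma,I_b)+O(\varepsilon),$$
where $C_D$ does not depend on $\Gamma$ and the implicit constant depends only on $\gamma$.

Take $(\Gamma_n)$ from Lemma 12. Choose $\varepsilon$ small compared with $\limsup P(\Gamma_n,I_b)-\liminf P(\Gamma_n,I_b)$, and then take $D$ large. Then $P(\Gamma_n^*,H)$ does not converge. However, $(\Gamma_n^*)$ is left convergent, because the girth of $\Gamma_n$ tends to infinity.

Finally, the bound in (13) needs only $\gamma<1$. It shows that $P(\Gamma_n^*,H_s)$ also fails to converge for $s<1$ close enough to $1$. The target $H_s$ has positive weights and $c(H_s)\le\gamma/D$. This proves Theorem 1(b). ∎
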